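\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Global Sobolev estimates for the Hessian equation]{Global Sobolev estimates for the Hessian equation with a measurable density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the $k$-Hessian equation, $2\le k\le n$, with zero boundary values on a smooth, uniformly $(k-1)$-convex domain in $\R^n$. The density is only assumed to be measurable and to lie between positive constants $\lambda$ and $\Lambda$. We prove $W^{2,p}$ estimates up to the boundary for an explicit range of exponents $p>1$ that does not depend on $n$. Let $p_*=(\sqrt\Lambda+\sqrt\lambda)/(\sqrt\Lambda-\sqrt\lambda)$. For $k=2$ the range is $p<p_*$, for every $k$ it contains all $p<p_*-1$, and for every $k$ the estimate fails when $p>p_*$. A weighted version gives $W^{2,p}_{loc}$ estimates with $p>k$ for an inverse iterative scheme for the Hessian eigenvalue.
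\end{abstract}
\maketitle

\section{Introduction and statements of the main results}
This paper is about $k$-Hessian versions of the Sobolev estimates for the Monge-Amp\`ere equation with a rough right hand side. We first review those estimates.

\subsection{The Monge-Amp\`ere equation with a measurable density}
Let $u$ be a convex solution of $\det D^2u=f$ in a bounded convex domain, vanishing on the boundary, where $0<\lambda\le f\le\Lambda$. Caffarelli \cite{C1,C2} showed that $u$ is strictly convex, and that $u\in W^{2,p}_{loc}$ when $\Lambda/\lambda$ is close to $1$ in terms of $n$ and $p$. By the examples of Wang \cite{W95}, no fixed $p>1$ works for all $\Lambda/\lambda$. De Philippis and Figalli \cite{DF} proved that $u\in W^{2,1}_{loc}$, and this was improved to $W^{2,1+\e}_{loc}$ in \cite{DFS,Sc}. Estimates up to the boundary rest on Savin's localization theorem \cite{S1,S2}. In the plane, the sharp Hessian integrability was recently found by Lu, Yan, Yu and Zhou \cite{LYYZ}. The arguments in higher dimensions use convex sections and affine invariance.

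\subsection{The $k$-Hessian equation}
Let $2\le k\le n$. For a symmetric matrix $A$, let $S_j(A)$ be the $j$-th elementary symmetric function of its eigenvalues, and let
$$\Gamma_k=\{A: S_j(A)>0\text{ for }j=1,\dots,k\}.$$
A $C^2$ function is $k$-admissible if its Hessian lies in $\Gamma_k$. Throughout, $\Omega\subset\R^n$ is a bounded smooth domain that is uniformly $(k-1)$-convex, that is, its second fundamental form lies in $\Gamma_{k-1}$. We write $d$ for the signed distance to $\p\Omega$, positive in $\Omega$. We study
\begin{equation}\label{DP}
S_k(D^2u)=f\quad\text{in }\Omega,\qquad u=0\quad\text{on }\p\Omega.
\end{equation}
If $f\in C^\infty(\overline\Omega)$ is positive, there is a unique $k$-admissible solution $u\in C^\infty(\overline\Omega)$ \cite{CNS}. If $f\ge0$ is bounded and measurable, the solution is the unique $k$-convex $u\in C(\overline\Omega)$ whose Hessian measure is $f\,dx$ \cite{T97,TW}.

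When $k<n$, convexity and affine invariance are both lost. In his work on the Hessian eigenvalue, Le \cite{Le} pointed to the absence of a $k$-Hessian version of Caffarelli's theory as the obstacle to further progress. Much has been done since. For continuous positive $f$, Lyu \cite{Ly3} obtained global $W^{2,p}$ estimates for all $p$ when $3\le k\le n-1$, after treating $k=2$. For measurable $f$ with $\lambda\le f\le\Lambda$ and $k=2$, estimates in $W^{2,1+\e}$ for some $\e>0$ are due to He \cite{He} and Lyu \cite{Ly1}, and the latter include a global estimate. For such $f$ and $3\le k\le n-1$, the best Sobolev estimate that we know in the literature is the $W^{2,1}$ estimate of Lyu \cite{Ly2}. He also shows that the exponent $1$ cannot be improved for local solutions, even if $f\equiv1$. Lyu's global results allow nonzero boundary values, which we do not treat.

\subsection{Global estimates with explicit exponents}
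For $0<\lambda\le\Lambda$, set
$$K=\sqrt{\Lambda/\lambda},\qquad p_*=\frac{K+1}{K-1}\in(1,\infty],$$
and
\begin{equation}\label{pk}
p_2=p_*,\qquad p_k=\max\Big\{p_*-1,\ 1+\frac1{12kK}\Big\}\quad\text{for }k\ge3.
\end{equation}

\begin{thm}[Global $W^{2,p}$ estimate]\label{main}
Let $f$ be measurable with $\lambda\le f\le\Lambda$, and let $u$ solve (\ref{DP}). Then, for $1\le p<p_k$, we have $u\in W^{2,p}(\Omega)$ and
$$\|u\|_{W^{2,p}(\Omega)}\le C(n,k,p,\lambda,\Lambda,\Omega).$$
\end{thm}

\begin{thm}[Failure above $p_*$]\label{sharp}
Let $2\le k\le n$, $0<\lambda<\Lambda$ and $p>p_*$. There are an ellipsoid $\Omega$ and a measurable $f$ with $\lambda\le f\le\Lambda$ such that the solution of (\ref{DP}) is not in $W^{2,p}_{loc}(\Omega)$.
\end{thm}

Thus the critical exponent equals $p_*$ for $k=2$, in every dimension. For every $k$ and $n$ it lies in $[p_*-1,p_*]$, and it exceeds $1$ by an amount of order $K^{-1}$ as $K\to\infty$. We do not determine its exact value for $k\ge3$.

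\subsection{Degenerate densities and the inverse iterative scheme}
Theorem \ref{main} is the case $\varphi\equiv1$ of the following result.

\begin{thm}[Weighted estimate]\label{weight}
Let $m\ge1$, and let $\varphi\ge0$ be a nonzero function on $\overline\Omega$ such that $\varphi^{1/m}$ is Lipschitz. Let $u$ solve (\ref{DP}) with $\lambda\varphi\le f\le\Lambda\varphi$. If $1\le p<\min\{p_k,m+1\}$, then $u\in W^{2,p}_{loc}(\Omega\cap\{\varphi>0\})$ and
$$\int_{\{\varphi>0\}}\varphi\,|D^2u|^p\,dx\le C.$$
The constant depends only on $n,k,m,p,\lambda,\Lambda,\Omega$, an upper bound for $\|\varphi^{1/m}\|_{C^{0,1}}$ and a positive lower bound for $\sup\varphi$.
\end{thm}

If $f$ is continuous and positive on $\overline\Omega$, we may take $\varphi$ smooth and close to $f$. This recovers the estimates of \cite{S2,Ly3} for all $p$, in the case of smooth domains and zero boundary values.

To compute the $k$-Hessian eigenvalue, Le \cite{Le} introduced the scheme
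\begin{equation}\label{IIS}
S_k(D^2u_{j+1})=R_k(u_j)|u_j|^k+(j+1)^{-2}\ \text{ in }\Omega,\qquad u_{j+1}=0\ \text{ on }\p\Omega.
\end{equation}
Here $R_k(u)=\int_\Omega|u|S_k(D^2u)\big/\int_\Omega|u|^{k+1}$, and $u_0\in C^2(\overline\Omega)$ is $k$-admissible with $u_0\le0$. He proved a $W^{2,1}$ type convergence along subsequences, and proposed upgrading it to $W^{2,p}_{loc}$ for some $p>k$. Theorem \ref{weight} supplies the estimate needed for this.

\begin{cor}\label{scheme}
For $1\le p<k+1$, the integrals $\int_\Omega d^k|D^2u_j|^p\,dx$, $j\ge2$, are uniformly bounded, and $u_j$ converges in $W^{2,p}_{loc}(\Omega)$ to a nonzero $k$-Hessian eigenfunction.
\end{cor}

The proof of Theorem \ref{weight} has two parts. The first is a boundary estimate, which takes the place of Savin's localization theorem. It uses no pointwise lower bound on the density.

\begin{thm}[Almost $C^{1,1}$ expansion at the boundary]\label{bdry}
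Let $u\in C^\infty(\overline\Omega)$ be $k$-admissible, with $u=0$ on $\p\Omega$, $S_k(D^2u)\le\Lambda$ and $u\le-c_0d$ in $\Omega$, where $c_0>0$. For every $\beta\in(0,1)$ there is $C=C(n,k,\beta,\Lambda,c_0,\Omega)$ such that $\|Du\|_{C^\beta(\p\Omega)}\le C$ and
$$|u(x)-Du(x_0)\cdot(x-x_0)|\le C|x-x_0|^{1+\beta}\qquad\text{for }x_0\in\p\Omega,\ x\in\overline\Omega.$$
\end{thm}

We prove it by combining barriers of Caffarelli-Nirenberg-Spruck type with the doubling of variables of Ishii and Lions \cite{IL}. It allows us to extend $u$ across $\p\Omega$ to a $k$-convex function $U$ whose Hessian outside $\Omega$ is as integrable as we wish.

In the second part, we compare $U$ with the least function $V_M\ge U$ such that $\Delta V_M\le M$. This obstacle problem for the Laplacian preserves $k$-admissibility, because $V_M$ is a supremum of averages of translates of $U$. Integrating the resulting inequalities in $M$ reduces the estimate to elementary inequalities in two real variables, in the spirit of Burkholder's method \cite{Bu}. No covering argument is involved, which is why the exponents do not depend on $n$.

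Section \ref{hyp} collects algebraic facts about $S_k$. Theorem \ref{bdry} is proved in Section \ref{bsec}, and the obstacle problem is studied in Section \ref{osec}. Theorem \ref{weight} and Corollary \ref{scheme} are proved in Section \ref{gsec}, and Theorem \ref{sharp} in Section \ref{ssec}.

\section{Hyperbolic polynomials and the G\r{a}rding cone}\label{hyp}
We identify symmetric matrices with quadratic forms, and we write $S_k^{ij}=\p S_k/\p A_{ij}$. The following facts are standard; see \cite{G,T95,W09}.

The set $\Gamma_k$ is an open convex cone, invariant under orthogonal conjugation. Its closure contains the nonnegative matrices, and $S_k=0$ on $\p\Gamma_k$. The functions $S_k^{1/k}$ and $(S_k/S_1)^{1/(k-1)}$ are concave on $\Gamma_k$, and they do not decrease when an element of $\overline{\Gamma_k}$ is added. On $\Gamma_k$ we have $|A|\le\tr A$ and $S_k(A)\le(\tr A)^k$. Finally, $S_k^{ij}(D^2U)$ is divergence free. Hence, for smooth $U$ and compactly supported $\zeta\in C^{1,1}$,
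\begin{equation}\label{null}
\int S_k^{ij}(D^2U)D_{ij}\zeta\,dx=0,\qquad\int\big[S_k(D^2U+D^2\zeta)-S_k(D^2U)\big]dx=0.
\end{equation}

The first lemma is a known consequence of hyperbolicity; compare \cite[Lemma 2.2]{Ly3}.

\begin{lem}\label{trace}
If $A,B\in\Gamma_k$, then $S_k^{ij}(B)A_{ij}\ge S_k(B)\tr A/\tr B$.
\end{lem}
\begin{proof}
By G\r{a}rding's theorem \cite{G}, $S_k(tB+A)=S_k(B)\prod_{i=1}^k(t+\mu_i)$ with all $\mu_i>0$. Their sum is $\tau=S_k^{ij}(B)A_{ij}/S_k(B)$. The $B$-eigenvalues of $\tau B-A$ are $\tau-\mu_i\ge0$. So $\tau B-A\in\overline{\Gamma_k}$, and we take the trace.
\end{proof}

\begin{lem}\label{gain}
Let $X\in\Gamma_k$, and let $e$ be a unit vector with $g:=-X(e,e)>0$. If $|v\cdot e|\ge g/2$, then
$$S_k(X+g^{-1}v\otimes v)\ge c(n,k)g^k.$$
\end{lem}
\begin{proof}
The hypothesis forces $k<n$. Let $\xi_1\ge\dots\ge\xi_n=-T$ be the eigenvalues of $X$, so that $T\ge g$. Let $(\xi|i)$ be the vector $\xi$ with its $i$-th entry removed, and recall that $(\xi|i)\in\Gamma_{k-1}$. We claim that
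\begin{equation}\label{Fii}
S_{k-1}(\xi|i)\ge cT^k/(\xi_i+2T)\qquad\text{for all }i.
\end{equation}
Since $S_k(\xi|n)>TS_{k-1}(\xi|n)>0$, we have $(\xi|n)\in\Gamma_k$. Maclaurin's inequality then gives (\ref{Fii}) for $i=n$.

Let $i<n$, and put $m_j=S_j(\xi|i,n)$, where $(\xi|i,n)\in\Gamma_{k-1}$. From $S_{k-1}(\xi|i)>0$ we get $m_{k-1}>Tm_{k-2}$. It follows that $m_{k-1}\ge cT^{k-1}$, by Maclaurin's inequality, and that
$$S_{k-1}(\xi|n)=m_{k-1}+\xi_im_{k-2}\le m_{k-1}(\xi_i+2T)/T.$$
Expanding and using Newton's inequality, we find
$$S_{k-1}(\xi|i)S_{k-1}(\xi|n)-S_k(\xi)m_{k-2}=m_{k-1}^2-m_km_{k-2}\ge m_{k-1}^2/k.$$
These inequalities give (\ref{Fii}).

Thus $(S_k^{ij}(X))\ge cT^k(X+2TI)^{-1}$. By the Cauchy-Schwarz inequality, $(v\cdot e)^2\le2T(X+2TI)^{-1}(v,v)$. As $S_k$ is affine in rank-one directions,
$$S_k(X+g^{-1}v\otimes v)\ge g^{-1}S_k^{ij}(X)v_iv_j\ge cT^{k-1}g\ge cg^k.\qedhere$$
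\end{proof}

Fix $t_0>0$ so small that, in $\{|d|\le2t_0\}$, the function $d$ is smooth and the matrix $\mathcal K=-D^2d|_{\nu^\perp}$, where $\nu=Dd$, stays in a compact subset of $\Gamma_{k-1}$. At a point of this strip, a symmetric matrix $A$ has a tangential block $A'=A|_{\nu^\perp}$, mixed entries, and a normal entry $A_{\nu\nu}$.

\begin{lem}\label{block}
There are $\e_0,N_0>0$, depending only on $n,k,\Omega$, with the following property. Suppose that $a>0$, that $|A'-a\mathcal K|\le\e_0a$, that the mixed entries are bounded by $b$, and that $A_{\nu\nu}\ge N_0(a+b^2/a)$. Then $A\in\Gamma_k$ and $S_k(A)\ge\e_0a^{k-1}A_{\nu\nu}$.
\end{lem}
\begin{proof}
For $j\le k$ we have $S_j(A)=A_{\nu\nu}S_{j-1}(A')+O(a^j+a^{j-2}b^2)$, and $S_{j-1}(A')\ge ca^{j-1}$ if $\e_0$ is small.
\end{proof}

\section{The boundary estimate}\label{bsec}
This section contains the proof of Theorem \ref{bdry}, and $u$ is as in that theorem. We start with a Lipschitz bound; interior versions can be found in \cite{He,LMZ}.

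\begin{lem}\label{lip}
We have $|u(x)-u(y)|\le C(n,k,\Lambda,\Omega)|x-y|$ on $\overline\Omega$.
\end{lem}
\begin{proof}
Comparison with a multiple of the solution of (\ref{DP}) with $f=1$ gives $-Cd\le u\le0$. Let $\rho=\operatorname{diam}\Omega$ and $s=|x-y|$. Suppose that $u(y)-u(x)-H(s-s^2/4\rho)$ has a positive maximum. If $H$ is large, it is attained at interior points $x\ne y$.

Put $X=D^2u(y)$, $Y=D^2u(x)$ and $e=(y-x)/s$. Moving $x$ in the direction $\xi$ and $y$ in the direction $\xi+\sigma e$, we get
$$Y(\xi,\xi)\ge X(\xi+\sigma e,\xi+\sigma e)+H\sigma^2/2\rho.$$
The choice $\xi=0$ gives $g:=-X(e,e)\ge H/2\rho$. The choice $\sigma=Xe\cdot\xi/g$ gives $Y\ge X+g^{-1}Xe\otimes Xe$. By Lemma \ref{gain}, $\Lambda\ge cg^k$, which bounds $H$.
\end{proof}

Let $\gamma=-\p_\nu u$ on $\p\Omega$, so that $c_0\le\gamma\le C$. For $\beta\in[0,1)$, we say that $(P_\beta)$ holds if for each $\e>0$ there is $C_\e=C_\e(n,k,\beta,\Lambda,c_0,\Omega)$ such that
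$$|u(x)+\gamma(x_0)d(x)|\le\e|x-x_0|^2+C_\e d(x)^{1+\beta}\qquad\text{for }x_0\in\p\Omega,\ x\in\overline\Omega.$$
Clearly $(P_0)$ holds. We assume $(P_\beta)$ and prove $(P_{\beta'})$, where
$$\beta'=\beta+\frac{1-\beta}{k}.$$
Below, $t_1<t_0$ is a small constant, which we may decrease finitely many times. Define
$$\omega(s,t)=\sup\{u(y)-u(x): d(x)=d(y)=t,\ |x-y|\le s\}.$$

\begin{lem}\label{mix}
If $0<\tau\le t\le t_1$ and $0<s\le t^{(1-\beta)/k}$, then
$$\frac{\omega(s,\tau)}{\tau}\le2\,\frac{\omega(C_1s,t)}{t}+Ct^{\beta'}.$$
\end{lem}
\begin{proof}
Write two competitors for $\omega(s,\tau)$ as $x_0+\tau\nu(x_0)$ and $y_0+\tau\nu(y_0)$, where $x_0,y_0\in\p\Omega$ and $|x_0-y_0|\le Cs$. Let $\Phi(x)=y_0+R(x-x_0)$, where $R$ is a rotation with $R\nu(x_0)=\nu(y_0)$ and $|R-I|\le Cs$. Near $x_0$, the function $d\circ\Phi-d$ has Hessian $O(s)$, and it vanishes at $x_0$ together with its gradient. Writing $r=|x-x_0|$, we therefore have
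\begin{equation}\label{rigid}
|\Phi(x)-x|\le Cs,\qquad|d(\Phi(x))-d(x)|\le Csr^2\qquad\text{on }\overline\Omega.
\end{equation}

Fix a small $\e>0$. By $(P_\beta)$, if $A\ge1$ is large, the function
$$\psi=-(\gamma(x_0)+2At^\beta)d+At^{\beta-1}d^2-2\e r^2$$
satisfies $\psi\le u-\e r^2$ in $\{0\le d\le t\}$. Let $\theta=C_2t^{(1-\beta)/k}\le\frac12$ and $\mu=\omega(C_1s,t)/t\le C$, with $C_1$ and $C_2$ large. In $O=\{x:0<d(x)<t,\ \Phi(x)\in\Omega\}$, consider
$$w=(1-\theta)u\circ\Phi+\theta\psi-\mu d.$$
The Hessian of $\theta\psi-\mu d$ has tangential block $a\mathcal K-4\e\theta I$, with $c_0\theta\le a\le C$. It has no mixed entries, and its normal entry is at least $\theta t^{\beta-1}$, which is large for small $t_1$. By Lemma \ref{block}, this Hessian lies in $\Gamma_k$ and its $S_k$ is at least $cC_2^k>\Lambda$. So $w-u$ has no local maximum in $O$.

We check that $w\le u$ on $\p O$. We may assume that $C_2$ is so large that the terms $Csr^2$ below are at most $\theta\e r^2$.
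\begin{itemize}
\item If $d(x)=0$, then $w\le0=u$.
\item If $\Phi(x)\in\p\Omega$, then $d(x)\le Csr^2$ by (\ref{rigid}). So $u(\Phi(x))=0\le u(x)+Csr^2$.
\item If $d(x)=t$, project $\Phi(x)$ along the normal onto $\{d=t\}$. By (\ref{rigid}) and Lemma \ref{lip}, $u(\Phi(x))\le u(x)+\omega(C_1s,t)+Csr^2$.
\end{itemize}
In the last two cases, $w\le u$ follows from $\psi\le u-\e r^2$ and the choice of $\mu$.

Hence $w\le u$ on $\overline O$. At $x=x_0+\tau\nu(x_0)$ we have $u-\psi\le Ct^\beta\tau$ by $(P_\beta)$. Therefore
$$(1-\theta)\big[u(\Phi(x))-u(x)\big]\le\mu\tau+C\theta t^\beta\tau,$$
and $\theta t^\beta=C_2t^{\beta'}$.
\end{proof}

\begin{lem}\label{tan}
Let $q=(1+\beta')/2$. Then $\omega(s,t)\le Cst^q$ for all $s>0$ and $0<t\le t_1$.
\end{lem}
\begin{proof}
It suffices to treat $s\le t^q$. Indeed, nearby points of $\{d=t\}$ can be joined by a short curve in that hypersurface, and for distant points we use $|u|\le Ct$.

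Let $P(s,t)=st^q-s^2/4$, so that $\frac34st^q\le P\le st^q$ for $s\le t^q$. Let $H$ be the supremum of $(u(y)-u(x))/P(s,t)$ over all pairs with
$$d(x)=d(y)=t\le t_1,\qquad0<s=|x-y|\le t^q.$$
It is finite, since $u/d$ is smooth near $\p\Omega$. Suppose that $H$ is large. The function
$$u(y)-u(x)-\tfrac H2P(s,t)$$
has a positive maximum on this set of pairs, attained at some $(x,y)$ with $s,t>0$.

{\it The maximum is not on the boundary of the set of pairs.} Fix $L$ so large that $C_1\le L^q$ and $2C_1L^{q-1}\le\frac14$. By Lemma \ref{lip}, we have $t<t_1/L$ if $H$ is large. Suppose that $s=t^q$. Since $q>(1-\beta)/k$, we can apply Lemma \ref{mix} with the depths $t$ and $Lt$. Using the definition of $H$ and $\beta'=2q-1$, we get
$$u(y)-u(x)\le t\big[2HC_1s(Lt)^{q-1}+C(Lt)^{2q-1}\big]\le(\tfrac14H+C)t^{2q}<\tfrac H2P(s,t).$$
This is a contradiction. So $s<t^q$.

{\it Second variation.} Let $X=D^2u(y)$ and $Y=D^2u(x)$. Let $R$ be a rotation with $R\nu(x)=\nu(y)$ and $|R-I|\le Cs$. Choose a unit vector $e\perp\nu(y)$ with $e=(y-x)/s+O(s)$.

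Given $\xi\in\R^n$ and $\sigma\in\R$, put $\eta=R\xi+\sigma e$ and $x(h)=x+h\xi$. Let $y(h)$ be the point on the normal line through $y+h\eta$ at which $d=d(x(h))$. Since $\eta\cdot\nu(y)=\xi\cdot\nu(x)$, we have $\dot y=\eta$ and $\ddot y=\vartheta\nu(y)$ at $h=0$, where
$$\vartheta=D^2d(x)(\xi,\xi)-D^2d(y)(\eta,\eta)=O(s|\xi|^2+|\sigma||\xi|+\sigma^2).$$
The functions $s(h)=|y(h)-x(h)|$ and $t(h)=d(x(h))$ satisfy
$$\dot s=(1+O(s^2))\sigma+O(s|\xi|),\quad\ddot s=O\big(s(|\xi|^2+\sigma^2)\big),\quad\dot t=\xi\cdot\nu(x),\quad\ddot t=D^2d(x)(\xi,\xi).$$
The second order condition at the maximum is
\begin{equation}\label{second}
Y(\xi,\xi)\ge X(\eta,\eta)+Q(\xi,\xi)+2\sigma\,b\cdot\xi+b_0\sigma^2,
\end{equation}
where the matrix $Q$, the vector $b$ and the number $b_0$ are defined by
\begin{multline*}
Q(\xi,\xi)+2\sigma\,b\cdot\xi+b_0\sigma^2\\
=\vartheta\,\p_\nu u(y)-\tfrac H2\big(P_{ss}\dot s^2+2P_{st}\dot s\dot t+P_{tt}\dot t^2+P_s\ddot s+P_t\ddot t\big).
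\end{multline*}
Here $P_{ss}=-\frac12$, $|P_s|\le1$, $P_{st}=qt^{q-1}$, $P_t=qst^{q-1}$ and $P_{tt}=-q(1-q)st^{q-2}$.

Put $a=\frac H2qst^{q-1}$. At the point $x$, the tangential block of $Q$ is $a\mathcal K+O(Hs)=a(\mathcal K+O(t^{1-q}))$. Its mixed entries are $O(a)$, and its normal entry is at least $ca/t$. By Lemma \ref{block}, $Q\in\Gamma_k$ if $t_1$ is small.

Next, $b_0=H/4+O(1+Hs)\ge H/8$. The term with $P_{st}$ contributes only to the normal component of $b$. As $R^Te\perp\nu(x)$, it follows that
$$|Rb\cdot e|\le C(1+Hs)\le H/16.$$
Taking $\xi=0$ in (\ref{second}) gives $g:=-X(e,e)\ge H/8$. So $v=Xe+Rb$ satisfies $|v\cdot e|\ge g/2$. Taking $\sigma=v\cdot R\xi/g$ in (\ref{second}) gives
$$Y\ge R^T(X+g^{-1}v\otimes v)R+Q.$$
By Lemma \ref{gain}, $\Lambda\ge cg^k\ge cH^k$. This bounds $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bdry}]
We first deduce $(P_{\beta'})$. Fix $x_0\in\p\Omega$, a small $\e>0$ and a small $t>0$. Put $r=|x-x_0|$ and $\gamma_t=-u(x_0+t\nu(x_0))/t\in[c_0,C]$. By Lemma \ref{tan},
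$$|u+\gamma_tt|\le\e r^2+C_\e t^{1+\beta'}\qquad\text{on }\{d=t\}.$$
Hence $\psi_-\le u\le\psi_+$ on the boundary of $\{0<d<t\}$, where
$$\psi_\pm=-\gamma_td\pm\big[C_\e t^{\beta'}d+Nd(t-d)+\e r^2\big].$$
Take $N$ large and then $t$ small. Then $\Delta\psi_+<0$, and by Lemma \ref{block} the function $\psi_-$ is $k$-admissible with $S_k(D^2\psi_-)>\Lambda$. By comparison,
$$|u+\gamma_td|\le\e r^2+C_\e t^{\beta'}d\qquad\text{in }\{0\le d\le t\}.$$
Letting $x\to x_0$ along the normal gives $|\gamma(x_0)-\gamma_t|\le C_\e t^{\beta'}$. Choosing $t=d(x)$, we obtain $(P_{\beta'})$ for small $d(x)$. For the other points it is trivial.

Since $1-\beta'=(1-\frac1k)(1-\beta)$, iteration gives $(P_\beta)$ for every $\beta<1$. The expansion of $u$ follows, because $d(x)=\nu(x_0)\cdot(x-x_0)+O(|x-x_0|^2)$. Finally, apply $(P_\beta)$ at $x=x_0+t\nu(x_0)$ with two base points $x_0,y_0\in\p\Omega$. This gives
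$$t|\gamma(x_0)-\gamma(y_0)|\le C(|x_0-y_0|^2+t^{1+\beta}).$$
With $t=|x_0-y_0|^{2/(1+\beta)}$, we find that $\gamma$ is bounded in $C^{2\beta/(1+\beta)}(\p\Omega)$.
\end{proof}

\section{An obstacle problem and an integral inequality}\label{osec}
The next proposition gives the estimate for functions that are under control near the boundary of their domain.

\begin{prop}\label{key}
Let $D$ be a bounded smooth domain, and let $U\in C^\infty(\overline D)$ be $k$-admissible with Lipschitz constant at most $G$. Let $\varphi>0$ satisfy $\|\varphi^{1/m}\|_{C^{0,1}(\overline D)}\le G$. Let $Z\subset D$ be a Borel set and $b:Z\to[1,\infty)$ a Borel function. Assume that
\begin{enumerate}
\item[(i)] $\lambda\varphi\le S_k(D^2U)\le\Lambda\varphi$ in $D\setminus Z$;
\item[(ii)] $U(y)\le U(x)+DU(x)\cdot(y-x)+b(x)|y-x|^2$ for all $x\in Z$ and $y\in D$;
\item[(iii)] all points of $D$ near $\p D$ belong to $Z$ and satisfy $b\le b_0$.
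\end{enumerate}
If $1\le p<\min\{p_k,m+1\}$, then
$$\int_D\varphi(\Delta U)^p\,dx\le C\mathcal E,\qquad\text{where }\mathcal E=1+\int_Zb^{p+k}\,dx$$
and $C=C(n,k,m,p,\lambda,\Lambda,G,b_0,|D|)$.
\end{prop}

\begin{proof}
Write $X=\Delta U$ and $f=S_k(D^2U)$, and let $M_0=2nb_0$.

{\it Step 1: the obstacle problem.} For $M\ge M_0$, let $V_M$ be the least function $V\ge U$ on $\overline D$ with $\Delta V\le M$, and let $N_M=\{V_M>U\}$. We use the following classical facts \cite{Fr,Ok}. The function $V_M$ is locally $C^{1,1}$, we have $\Delta V_M=M$ in the open set $N_M$, and $D^2V_M=D^2U$ a.e.\ outside $N_M$. Moreover,
\begin{equation}\label{stop}
V_M(x)=\sup_\tau\E\big[U(x+B_\tau)-M\tau\big].
\end{equation}
Here $B$ is Brownian motion with generator $\Delta$, and $\tau$ runs over the stopping times not exceeding the exit time of $x+B$ from $D$. The exit time $\tau_M$ from $N_M$ is optimal. We denote the law of $x+B_{\tau_M}$ by $\omega_{M,x}$.

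The sets $N_M$ decrease in $M$ and are empty for $M\ge\max X$. Put $N=N_{M_0}$, and define the bounded function $\Theta$ on $N$ by $N_M=\{\Theta>M\}$. By (ii), $x\notin N_M$ if $x\in Z$ and $M\ge2nb(x)$. Hence
\begin{equation}\label{ThZ}
N\subset\subset D,\qquad\Theta\le2nb\ \text{ on }N\cap Z.
\end{equation}
Also $X\le M$ a.e.\ outside $N_M$. So $X\le M_0$ a.e.\ outside $N$, and $X\le\Theta$ a.e.\ in $N$. It remains to bound the total mass of the finite measure $d\mu=\varphi\,\Theta^p\,dx$ on $N$.

Let $x\in N_M$. For small $z$, we can use the stopping time $\tau_M$ belonging to $x$ in (\ref{stop}) at the point $x+z$. This gives a smooth lower bound for $V_M$, with equality at $z=0$. Therefore $D^2V_M(x)\ge\int D^2U\,d\omega_{M,x}$. In particular $D^2V_M(x)\in\Gamma_k$. Setting $f_M=S_k(D^2V_M)$, we obtain from the concavity of the Hessian quotient
\begin{equation}\label{quot}
\int\Big(\frac{Mf}{X}\Big)^{\frac1{k-1}}d\omega_{M,x}\le f_M(x)^{\frac1{k-1}}.
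\end{equation}
Since $V_M-U$ has compact support, (\ref{null}) and Lemma \ref{trace} give
\begin{equation}\label{mass}
\int_{N_M}X=M|N_M|,\qquad\int_{N_M}f_M=\int_{N_M}f,\qquad\int_{N_M}f\Big(\frac MX-k\Big)\le0.
\end{equation}
The first identity implies that $M|N_M|\le M_0|D|$.

We also need to know that $\omega_{M,x}$ is concentrated near $x$. From $V_M\ge U$ we get
$$M\E\tau_M\le G\,\E|B_{\tau_M}|\le G(2n\E\tau_M)^{1/2}.$$
So $\E\tau_M\le CM^{-2}$ for every starting point. By the Markov property, $\E\tau_M^j\le j!(CM^{-2})^j$ for all $j$. The Burkholder-Davis-Gundy inequality then gives $\E|B_{\tau_M}|^m\le CM^{-m}$. As $\varphi^{1/m}$ is Lipschitz, we conclude that for each $\e>0$
\begin{equation}\label{conc}
\int|\varphi-\varphi(x)|\,d\omega_{M,x}\le\e\varphi(x)+C_\e M^{-m}.
\end{equation}

{\it Step 2: a balayage identity.} Let $\sigma_M=\int_{N_M}\omega_{M,x}\,dx$. We claim that, for every bounded Borel function $\zeta(y,M)$,
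\begin{equation}\label{bal}
\int_{M_0}^\infty\!\!\int\zeta(y,M)\,d\sigma_M(y)\,dM=\int_N\zeta(y,\Theta(y))\,(\Theta-X)(y)\,dy.
\end{equation}
Let $\psi_M(x)=\E\tau_M$. By (\ref{stop}), $V_M(x)$ is convex in $M$ and $-\psi_M(x)$ is a subgradient. So $V_M-U=\int_M^\infty\psi_s\,ds$. By Dynkin's formula and the symmetry of the Green function of $N_s$, we have $\Delta\psi_s=\sigma_s-\chi_{N_s}$ in the sense of distributions. Taking Laplacians, we find
$$(M-X)\chi_{N_M}=\int_M^\infty\sigma_s\,ds-(\Theta-M)\chi_{N_M}.$$
Thus $\int_M^\infty\sigma_s\,ds=(\Theta-X)\chi_{\{\Theta>M\}}\,dy$. This is (\ref{bal}) for the characteristic functions of sets $E\times(M,\infty)$, and the general case follows.

{\it Step 3: three integral inequalities.} On $N$, put
$$t=X/\Theta\in(0,1],\qquad g=f/\varphi.$$
We call a function $F(t,g)$ {\it good} if, for each $\e>0$,
$$\int_NF(t,g)\,d\mu\le\e\mu(N)+C_\e\mathcal E.$$
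Fix $a,c>0$ and $z_0>1$, and let $h(z)=(k-1)(\min\{z,z_0\}^{1/(k-1)}-1)$. We claim that the following functions are good:
\begin{align*}
F_0&=t-1+\frac1p,\\
F_1&=(1-t)\Big[h\Big(\frac g{ct}\Big)-a\Big]+\frac1p\Big(1+a-\frac gc\Big),\\
F_2&=g\Big(\frac1{(p+1)t}-\frac kp\Big).
\end{align*}

For $F_1$, let $\zeta(y,M)=\varphi\,[h(Mf/(c\varphi X))-a]$, with all functions evaluated at $y$. For fixed $w>0$, the function $\varphi\mapsto\varphi h(w/\varphi)$ has a Lipschitz constant depending only on $k$ and $z_0$. So, by (\ref{conc}), we may replace $\varphi(y)$ by $\varphi(x)$ when integrating against $\omega_{M,x}$, at the cost of a small error. Using (\ref{quot}) and $(k-1)(z^{1/(k-1)}-1)\le z-1$, we get
$$\int\zeta(\cdot,M)\,d\omega_{M,x}\le\frac{f_M(x)}c-(1+a-\e)\varphi(x)+C_\e M^{-m}.$$
Integrate over $x\in N_M$, and use (\ref{mass}) to replace $f_M$ by $f$. Then multiply by $M^{p-1}$ and integrate in $M$. By (\ref{bal}),
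\begin{multline*}
\int_N(1-t)\Big[h\Big(\frac g{ct}\Big)-a\Big]d\mu\\
\le\int_N\frac{\Theta^p-M_0^p}p\Big(\frac fc-(1+a-\e)\varphi\Big)dx+C_\e\int_{M_0}^\infty M^{p-1-m}|N_M|\,dM.
\end{multline*}
The last integral is bounded, since $|N_M|\le C/M$ and $p<m+1$. The terms with $M_0^p$ are bounded above by a constant. So $F_1$ is good. The same argument with $\zeta=-\varphi$ shows that $F_0$ is good.

For $F_2$, multiply the last inequality in (\ref{mass}) by $M^{p-1}$ and integrate in $M$. This gives
$$\int_NF_2\,d\mu\le C\int_Nf/X\le C\int_N(1+f)\le C\mathcal E,$$
where we used $f\le X^k$, (i) and (\ref{ThZ}).

Each $F_i$ is bounded below by $-C(1+g)$, and $\int_{N\cap Z}(1+g)\,d\mu\le C\mathcal E$ by (\ref{ThZ}). Therefore $\mu(N)\le C\mathcal E$ as soon as some combination of the $F_i$ with nonnegative coefficients has a positive lower bound on $(0,1]\times[\lambda,\Lambda]$.

{\it Step 4: positivity.} Replacing $\varphi$ by $\lambda\varphi$, we may take $\lambda=1$. Since $p<p_k$ is an open condition, we may increase $K$ slightly and assume that $1\le g\le\Lambda<K^2$. By (\ref{pk}), there are three cases.

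{\it Case 1: $p\le1+1/(12kK)$.} Let $F=F_2+12k^2K^2F_0$. Note that $p\le2$ and $1-1/p\le1/(12kK)$. If $t\ge1/(6k)$, then $F_0\ge1/(12k)$ and $F_2\ge\frac13-kK^2$, so that $F\ge\frac13$. If $t\le1/(6k)$, then
$$F\ge\frac1{6t}+12k^2K^2t-kK\ge(2\sqrt2-1)kK.$$

In the other two cases, $p<p_0$ with $p_0=p_*$ or $p_0=p_*-1$. We use $F_1$ with $c=K$ and some $a\ge K-1$. Then $1+a-g/K$ has a positive lower bound for $g\le\Lambda$. So it suffices to prove that $F_1\ge0$ on $(0,1]\times[1,K^2]$ when $p$ is replaced by $p_0$. Choose $z_0$ with $h(z_0)\ge a$. Then $F_1\ge0$ wherever the truncation in $h$ is active, and we may ignore the truncation.

{\it Case 2: $k=2$ and $p_0=p_*$.} Take $a=K-1$. Here $h(z)=z-1$, so $F_1$ is affine in $g$. At the endpoints,
$$F_1(t,K^2)=\frac{K(1-t)^2}t\ge0,\qquad F_1(t,1)=\frac{(Kt-1)^2}{Kt}\ge0.$$

{\it Case 3: $p_0=p_*-1=2/(K-1)$.} Since $p\ge1$, we have $K<3$. Put $\kappa=K-1$ and $v=\kappa-\log K$. Then $0\le v\le\min\{\kappa/2,\kappa^2/2\}$. Take $a=\kappa+v$ and write $s=1-t$.

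Since $h(z)\ge\log z$, we may replace $h$ by $\log$. The resulting function is concave in $g$, so only the endpoints matter. At $g=K^2$, we use $\log(K/t)\ge\log K+s$ and obtain the lower bound
$$s^2-2vs+\tfrac12\kappa v\ge v(\tfrac12\kappa-v)\ge0.$$
At $g=1$, we use $\log(1/(Kt))\ge1-Kt=Ks-\kappa$ and obtain the lower bound
$$Ks^2-(a+\kappa)s+\frac\kappa2\Big(a+\frac\kappa K\Big)\ge\frac{\kappa^2+2\kappa^2a-a^2}{4K}.$$
This is nonnegative, because $a^2-\kappa^2=v(a+\kappa)\le\kappa^2a$.
\end{proof}

\begin{rem}
For $k\ge3$, the exponent $1/(k-1)$ in (\ref{quot}) is what prevents this argument from reaching $p_*$.
\end{rem}

\section{Global estimates and the inverse iterative scheme}\label{gsec}
We shall use the lower bound $c\,d(x)d(y)$ for the Green function of the Laplacian in $\Omega$; see \cite{BC}. It implies that a $k$-admissible function vanishing on $\p\Omega$ satisfies
\begin{equation}\label{hopf}
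-u\ge c\,d\int_\Omega d\,\Delta u\,dy.
\end{equation}

\begin{proof}[Proof of Theorems \ref{weight} and \ref{main}]
We first assume that $f$ and $\varphi$ are smooth and positive on $\overline\Omega$, so that $u\in C^\infty(\overline\Omega)$. Since $\Delta u\ge f^{1/k}$, (\ref{hopf}) gives $u\le-c_0d$, with $c_0$ depending only on the stated data. So Theorem \ref{bdry} applies. Fix $\beta<1$ with $(1-\beta)(p+k)<1$, and put $\alpha=2\beta/(1+\beta)\in(\beta,1)$.

{\it Step 1: extension.} Extend $\gamma=-\p_\nu u$ to a function $\gamma\ge c_0$ on $\R^n$ with controlled $C^\alpha$ norm. Let $\gamma_r$ be its mollification at scale $r$. The derivatives of $(x,r)\mapsto\gamma_r(x)$ of order $i=1,2$ are $O(r^{\alpha-i})$. Write $\delta=-d$. Define $U=u$ in $\overline\Omega$, and
$$U(x)=\delta\,\gamma_r(x)+A\delta^{1+\beta},\quad\text{where }r=L\delta^{(1+\beta)/2},\qquad\text{for }0<\delta\le\delta_0.$$
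Note that $r^\alpha=L^\alpha\delta^\beta$ and $\delta r^{\alpha-2}=L^{\alpha-2}$. By the chain rule, the Hessian of $\delta\gamma_r$ has
\begin{itemize}
\item tangential block $\gamma_r\mathcal K+O(L^{\alpha-2}+L^\alpha\delta^\beta)$;
\item mixed entries $O(r^{\alpha-1})=O(\delta^{(\beta-1)/2})$;
\item normal entry $O(r^\alpha/\delta)=O(L^\alpha\delta^{\beta-1})$.
\end{itemize}
Choose $L$ large, then $A$ large, and then $\delta_0$ small. By Lemma \ref{block}, $D^2U\in\Gamma_k$ in $\{0<\delta\le\delta_0\}$. In this strip $|D^2U|\le C\delta^{\beta-1}$, and $|DU(x)-Du(\bar x)|\le C\delta^\beta$, where $\bar x$ is the nearest point of $\p\Omega$.

Thus $U$ is $C^1$ across $\p\Omega$, it belongs to $W^{2,1}$, and its Lipschitz constant is controlled. Let $\ell_{x_0}$ be the tangent affine function of $U$ at $x_0\in\p\Omega$. Theorem \ref{bdry} and the bound on $DU$ give
\begin{equation}\label{exp}
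|U(y)-\ell_{x_0}(y)|\le C|y-x_0|^{1+\beta}\qquad\text{in }\{\delta\le\delta_0\}.
\end{equation}

{\it Step 2: mollification.} Let $D=\{\delta<\delta_0/2\}$, and let $U^\eta$ be a radial mollification of $U$ at a small scale $\eta$. It is smooth and $k$-admissible on $\overline D$. Extend $\varphi^{1/m}$ to a positive Lipschitz function on $\overline D$, and let $Z=D\cap\{d<\eta\}$.

Since $u$ is smooth and $\varphi>0$, condition (i) of Proposition \ref{key} holds for $U^\eta$ when $\eta$ is small, with constants as close to $\lambda$ and $\Lambda$ as we like. We take them so close that $p<p_k$ still holds.

Let $x\in Z$, let $\rho=\delta(x)_++\eta$, and put $W=U^\eta-\ell_{\bar x}$. By (\ref{exp}), $|W(y)|\le C(|y-x|+\rho)^{1+\beta}$. Moreover, $|D^2W|\le C\rho^{\beta-1}$ in $B_{\rho/5}(x)$. This follows from the bound on $D^2U$ if $\delta(x)\ge4\eta$, and from (\ref{exp}) otherwise. By interpolation, $|DW(x)|\le C\rho^\beta$. Treating $|y-x|\le\rho/5$ and $|y-x|\ge\rho/5$ separately, we obtain (ii) with
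$$b=C(\delta_++\eta)^{\beta-1}.$$
So (iii) holds as well. By the choice of $\beta$, the integral $\int_Zb^{p+k}$ is bounded independently of $\eta$. Applying Proposition \ref{key} and letting $\eta\to0$, we get
$$\int_\Omega\varphi|D^2u|^p\,dx\le\int_\Omega\varphi(\Delta u)^p\,dx\le C.$$

{\it Step 3: measurable densities.} Write $f=g\varphi$ with $\lambda\le g\le\Lambda$. Take smooth functions $g_j$ with $\lambda\le g_j\le\Lambda$ that converge to $g$ a.e. Take smooth positive $\varphi_j$ such that $\varphi_j^{1/m}\to\varphi^{1/m}$ uniformly, with bounded Lipschitz norms. By Lemma \ref{lip}, the smooth solutions with densities $g_j\varphi_j$ converge uniformly along a subsequence. By the weak continuity of Hessian measures and the comparison principle \cite{TW}, the limit is $u$. The estimate passes to the limit by weak lower semicontinuity; for $p=1$ we use the estimate for a slightly larger exponent. This proves Theorem \ref{weight}.

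Theorem \ref{main} follows by taking $\varphi\equiv1$ and $m>p$, and using Lemma \ref{lip}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{scheme}]
Let $w$ be a nonzero $k$-Hessian eigenfunction. We use the following facts from \cite[Theorems 1.2 and 1.3 and their proofs]{Le}.
\begin{enumerate}
\item[(a)] $R_k(u_j)$ converges to a positive number, and $u_j$ is bounded in $L^{k+1}(\Omega)$.
\item[(b)] For $j\ge1$, the integral $\int_\Omega|u_j||w|^k$ increases to a finite positive limit.
\item[(c)] If $u_{j_i}\to u_\infty$, then $D^2u_{j_i+1}\to(u_\infty/w)D^2w$ a.e.\ along a further subsequence.
\end{enumerate}

Let $\varphi_j$ be the right hand side of (\ref{IIS}). Where $D^2u_{j+1}\ge0$, we have $\det D^2u_{j+1}\le\varphi_j^{n/k}$. So the Aleksandrov maximum principle and (a) give
$$\|u_{j+1}\|_{L^\infty}\le C(1+\|u_j\|_{L^n})\le C\big(1+\|u_j\|_{L^\infty}^{1-1/n}\big).$$
Hence the $u_j$ are uniformly bounded. By Lemma \ref{lip}, whose proof only needs $u\in C^2(\Omega)\cap C(\overline\Omega)$, they are uniformly Lipschitz. So are the functions $\varphi_j^{1/k}$.

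Since $\int_\Omega|u_j|\le C\int_\Omega d\,\Delta u_j$, (b) and (\ref{hopf}) give $|u_j|\ge cd$. Thus $\varphi_j\ge cd^k$. Theorem \ref{weight}, with $\lambda=\Lambda=1$ and $m=k$, now yields the uniform bound for all $p<k+1$.

Suppose that $u_{j_i}\to u_\infty$ and $u_{j_i+1}\to v_\infty$ uniformly. By (c) and Vitali's theorem, after passing to a subsequence, $u_{j_i+1}\to v_\infty$ in $W^{2,p}_{loc}(\Omega)$ for all $p<k+1$. Moreover, $D^2v_\infty=\theta D^2w$, where $\theta=u_\infty/w$ is locally Lipschitz. The symmetry of third derivatives gives
$$D_a\theta\,D_{bl}w=D_b\theta\,D_{al}w\quad\text{a.e., for all indices }a,b,l.$$
Since $D^2w$ has rank at least $2$ in $\Omega$, the function $\theta$ is constant, and $v_\infty=\theta w$. By (b), this constant is positive and does not depend on the subsequence.
\end{proof}

\section{Failure of the estimate above the critical exponent}\label{ssec}
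We prove Theorem \ref{sharp} with a staircase laminate, as was done for planar elliptic equations in \cite{AFS}. The construction uses the following standard oscillation.

Suppose that a function has constant Hessian $A=\theta A_1+(1-\theta)A_2$ on an open set $O$, where $0<\theta<1$ and $A_1-A_2$ is a multiple of $e\otimes e$. For each $\e>0$ there is $\zeta\in C_c^\infty(O)$ with $|\zeta|\le\e$ such that $A+D^2\zeta$ stays within $\e$ of the segment $[A_1,A_2]$, and equals $A_1$ on an open set $O'\subset\subset O$ with $|O'|\ge(1-\e)\theta|O|$. Indeed, one takes $\zeta(z)=N^{-2}\chi(z)\zeta_0(Nz\cdot e)$, with a cutoff $\chi$, a suitable periodic function $\zeta_0$, and $N$ large.

\begin{proof}[Proof of Theorem \ref{sharp}]
Choose $\lambda<\lambda'<\Lambda'<\Lambda$ and $c=\sqrt{\lambda'\Lambda'}$ such that
$$p':=\frac c{c-\lambda'}+\frac c{\Lambda'-c}=\frac{\sqrt{\Lambda'}+\sqrt{\lambda'}}{\sqrt{\Lambda'}-\sqrt{\lambda'}}<p.$$
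Let $\xi\in\R^{n-2}$ have $k-2$ entries equal to $1$ and the others equal to a small $\eta>0$. Put $m_j=S_j(\xi)$ and $b=m_{k-1}/m_{k-2}$. The matrices $A(x,y)=\operatorname{diag}(x-b,y-b,\xi)$ satisfy
$$S_k(A(x,y))=m_{k-2}\,xy-bm_{k-1}+m_k.$$
As $\eta\to0$, we have $m_{k-2}\to1$ and $b,m_{k-1},m_k\to0$. So for small $\eta$ the matrix $A(\sqrt c,\sqrt c)$ is positive definite, and $\lambda<S_k(A(x,y))<\Lambda$ on the connected set $\{x>0,\ \lambda'\le xy\le\Lambda'\}$. Consequently, all these matrices lie in the open set
$$\mathcal U=\{A\in\Gamma_k:\lambda<S_k(A)<\Lambda\}.$$

Let $u_0(z)=\frac12A(\sqrt c,\sqrt c)(z,z)-1$ and $\Omega=\{u_0<0\}$. Fix a small $h>0$. A point $(x,y)$ with $xy=c$ is split in two steps.
\begin{itemize}
\item First, $(x,y)$ is a convex combination of $(\lambda'/y,y)$ and $(x',y)$, where $x'=(1+h)x$. The latter has weight $(c-\lambda')/(c-\lambda'+ch)$.
\item Next, $(x',y)$ is a convex combination of $(x',\Lambda'/x')$ and $(x',c/x')$. The latter has weight $(\Lambda'-c-ch)/(\Lambda'-c)$.
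\end{itemize}
Both segments correspond to rank-one segments in $\mathcal U$. The product of the two weights is $1-p'h+O(h^2)$. For small $h$, it exceeds $(1+h)^{-p''}$ for some $p''<p$.

We apply the oscillation repeatedly, with small summable errors. This produces smooth functions $u_j$ with $D^2u_j\in\mathcal U$, and open sets $\Omega=O_0\supset\supset O_1\supset\supset\cdots$, such that $u_{j+1}-u_j\in C_c^\infty(O_j)$ and
$$D^2u_j=A(x_j,c/x_j)\ \text{ on }O_j,\qquad x_j=(1+h)^j\sqrt c,\qquad|O_j|\ge(1+h)^{-jp''}|\Omega|.$$
The $u_j$ converge uniformly to a function $u$. By the weak continuity of Hessian measures, $u$ solves (\ref{DP}) for some $f$ with $\lambda\le f\le\Lambda$.

Suppose that $u\in W^{2,p}_{loc}(\Omega)$. For $j\ge1$, the function $u-u_j$ vanishes outside $O_j\subset\subset\Omega$. So the mean of $D_{11}u$ over $O_j$ is $x_j-b$. By Jensen's inequality,
$$\int_{O_1}|D_{11}u|^p\,dz\ge|O_j|(x_j-b)^p\to\infty\qquad\text{as }j\to\infty,$$
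which is a contradiction.
\end{proof}

\end{document}
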